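\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\median}{median}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\pl}{pl}
\DeclareMathOperator{\mon}{mon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathscr A}
\newcommand{\cR}{\mathscr R}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title{Moving SYZ singularities and the arithmetic action on the affine sphere}
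\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kontsevich and Soibelman that the piecewise linear
monodromy obtained by moving the $24$ singularities of an integral affine sphere
is determined by the induced isometry of the lattice $\mathrm{II}_{2,18}$. The
proof works on the whole $44$-dimensional moduli space of such spheres. The
motion of a singularity is written explicitly on a fixed non-archimedean K3
surface, by changing one entry of a median of valuations. We also show that this
surface is determined by its $K$-affine structure, which settles their
independence conjecture in residue characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the SYZ picture, a K3 surface is fibered over a sphere which carries an
integral affine structure with $24$ focus-focus singularities. Each singularity
can be moved along the line fixed by its monodromy. Kontsevich and Soibelman
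\cite{KS} call this moving the worms, and in symplectic geometry it is known as
a nodal slide \cite{Sym}. A sequence of such moves that returns to the original
affine structure leaves behind a piecewise linear homeomorphism of the sphere.
They conjectured that this homeomorphism depends only on an isometry of a
lattice, so that an arithmetic subgroup of $O(1,18)$ acts on the sphere.

This paper proves the conjecture by passing to the mirror. We use the technique
by which Yuan \cite{Yuan} writes singular non-archimedean SYZ fibrations through
truncated valuations and medians. In such a formula the position of the singular
fiber is a threshold, and the threshold does not enter the equations of the
total space. Yuan fixes the thresholds so as to match a given Lagrangian
fibration. Here we let them vary.

\subsection{Main result}
Put $\mu(q)=\min\{0,q\}$. For $s\in\R$, let $B_s$ be the oriented plane with
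coordinates $(a,q)$, equipped outside the \emph{node} $(s,0)$ with the two
integral affine charts
\begin{equation}\label{charts}
(a,q)\ \text{ on } U^-=\R^2\setminus [s,\infty)\times\{0\},\qquad
(a-\mu(q),q)\ \text{ on } U^+=\R^2\setminus(-\infty,s]\times\{0\}.
\end{equation}
An \emph{affine sphere} $B$ is an oriented $S^2$ with an integral affine
structure outside $24$ points, near each of which it is isomorphic to $B_s$ near
the node. A \emph{slide} replaces $B_s$ by $B_{s'}$ near an embedded segment $I$
joining $(s,0)$ to $(s',0)$ and containing no other node. It does not change the
underlying set.

An affine sphere has a lattice $H\cong \mathrm{II}_{2,18}$ and a period
$v\in H_\R$ with $v^2>0$, both transported by slides (\S\ref{s_A}). A
\emph{slide loop} $\ell$ at $B$ is a sequence of slides $B=B^0,B^1,\dots,B^k$
followed by an oriented affine isomorphism $\iota:B^k\to B$. It has two
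monodromies. The first, $\pl(\ell)$, is $\iota$ viewed as a piecewise linear
self-map of $B$. The second, $\mon(\ell)\in O(H)$, is the transport along the
slides followed by $\iota_*$.

Let $O_v\subset O(H)$ consist of the isometries that fix $v$ and preserve each
of the two components of $\{w\in H_\R\mid w\cdot v=0,\ w^2>0\}$. Let
$W_v\subset O_v$ be generated by the reflections in the classes $\delta\in H$
with $\delta^2=-2$ and $\delta\cdot v=0$. Their mirrors cut a component into
chambers, which $W_v$ permutes simply transitively. If $\Gamma_v$ is the
stabilizer of a chamber, then $O_v=W_v\rtimes\Gamma_v$. For rational $v$, the
group $O_v$ is arithmetic in $O(1,18)$.

\begin{thm}\label{main}
Let $\ell$ be a slide loop at an affine sphere with period $v$. Then
$\mon(\ell)\in O_v$. If $\mon(\ell)\in W_v$, then $\mon(\ell)=1$ and
$\pl(\ell)=\mathrm{id}$. Hence $\pl(\ell)$ depends only on the image of
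$\mon(\ell)$ in $O_v/W_v\cong\Gamma_v$, and Conjecture \ref{conj} holds.
\end{thm}

The conjecture concerns the bases of complex elliptic K3 surfaces with a
holomorphic two-form and $24$ nodal fibers. These depend on $38$ real
parameters, and fixing $v$ gives an $18$-dimensional leaf $\mathcal F_v$. Loops
in $\mathcal F_v$ are represented by slide loops \cite[\S3.3]{KS}, and $\mon$
maps $\pi_1(\mathcal F_v)$ onto $\Gamma_v$ \cite[\S6.7.1]{KS}.

\begin{conjecture}[{\cite[Conjecture 7]{KS}}]\label{conj}
The piecewise linear monodromy of $\pi_1(\mathcal F_v)$ is the composition of
$\pi_1(\mathcal F_v)\to\Gamma_v$ with a homomorphism from $\Gamma_v$ to the
group of integral piecewise linear homeomorphisms of $S^2$.
\end{conjecture}

Kontsevich and Soibelman further expected the same reduction for the
$24$-dimensional leaves in the moduli space $\mathcal M_{44}$ of all affine
spheres. Theorem \ref{main} includes this case.

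\subsection{Outline of the argument}
Let $K$ be a complete, nontrivially valued non-archimedean field of residue
characteristic zero. A \emph{realization} of a $K$-affine structure $\cA$ on $B$
is a $K$-analytic surface $X$ with a two-form $\Omega$ and a map $\pi:X\to B$
that induces $\cA$. It is an affinoid torus fibration away from the nodes and
has the standard form near them (Definition \ref{real}). It comes with a section
$\gamma:B\to X$, the skeleton.

\begin{thm}\label{unique}
Every $K$-affine structure on an affine sphere has a realization
$(X,\Omega,\pi)$, and any two realizations are isomorphic.
\end{thm}

Existence is due to Kontsevich and Soibelman \cite[Theorem 5]{KS}, and we obtain
another proof along the way. Their construction depends on an infinite
collection of lines in $B$. They conjectured that the isomorphism class of
$(X,\Omega)$ does not depend on this choice \cite[Conjecture 11]{KS}. The
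uniqueness in Theorem \ref{unique} proves this for the fields above (Remark
\ref{KSrmk}).

Over the Novikov field $\Lambda=\C((T^\R))$, every affine sphere has a canonical
$\Lambda$-affine structure. Let $X(B)$ be its realization and put
$H_v=H\cap v^\perp$. Call $B$ \emph{rational} if it has an atlas with transition
maps in $SL_2(\Z)\ltimes\Q^2$ in which the nodes are rational points.

\begin{thm}\label{auto}
The group $H_v$ embeds in $\Pic X(B)$. For each slide loop $\ell$ at $B$, there
is an automorphism $\phi$ of $(X(B),\Omega)$ that acts on $H_v$ by $\mon(\ell)$
and satisfies $\phi\circ\gamma=\gamma\circ\pl(\ell)$. If $B$ is rational, then
$X(B)$ is a projective K3 surface and the embedding is isometric.
\end{thm}

For rational $B$, Theorem \ref{main} then follows from the Torelli theorem. The
general case follows by approximation.

\subsection{Explicit motion of a singular fiber}
On the analytification of $S=\{xy=1+z,\ z\neq0\}$, define
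\begin{equation}\label{median}
\pi_s(x,y,z)=\Big(\median\big\{\val x,\ \ s,\ \ \mu(\val z)-\val y\big\},\ \
\val z\Big)\in B_s .
\end{equation}
The surface $S$ does not depend on $s$, and passing from $\pi_s$ to $\pi_{s'}$
changes the map only over the segment $I$. Thus a slide can be performed on a
realization without changing $X$, $\Omega$ or $\gamma$. After a slide loop, we
have two fibrations of one surface over one base. Theorem \ref{unique} provides
an automorphism that carries one to the other.

The paper is organized as follows.
\begin{itemize}
\item In \S\ref{s_A}, we describe the lattice and the period, and we reduce
Theorem \ref{main} to rational spheres.
\item In \S\ref{s_B}, we study (\ref{median}) and show that realizations follow
slides of arbitrary length.
\item In \S\ref{s_glue}, we contract a cellular complex of functions without
loss of norm. This gives Theorem \ref{unique}.
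\item In \S\ref{s_proof}, we construct line bundles, prove projectivity, and
deduce Theorems \ref{auto} and \ref{main}.
\end{itemize}

\subsection{Relation to earlier work}
The surface $S$ with a fibration by truncated valuations is the local model of
\cite[\S8]{KS}. A retraction with a movable singular point appears for quartics
in \cite[\S4.2.5]{KS}, and (\ref{median}) puts these in the median form of
\cite{Yuan}. The suggestion that the independence conjecture should imply the
statement on $\mathcal M_{44}$ is made in \cite[\S6.7.1]{KS}.

Slides correspond to flops of Kulikov models \cite{AET}. For log Calabi--Yau
surfaces, Hacking and Keating \cite{HK} show that automorphisms are mirror to
recombinations of slides, and Karwa and Lai \cite{KL} show that the $K$-affine
structure determines the surface. Filip \cite{Fil} studies the piecewise linear
maps induced by automorphisms of degenerating K3 surfaces. Other constructions
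of a mirror from the base are given by Gross and Siebert \cite{GS} and by Groman
\cite{Gro}. The latter also uses an orthonormal monomial basis over a polygon
around a singular point, with restriction to its vertices. To our knowledge,
neither of the two conjectures has been proved before.

\section{Slides on the affine sphere: A side}\label{s_A}

\subsection{The lattice and the period}
Let $B_0\subset B$ be the complement of the nodes. Let $\Aff$ and $\cR$ be the
direct images to $B$ of the sheaves of integral affine functions and of flat
integral covectors on $B_0$. Near a node their sections are $kq+c$ and $k\,dq$,
with $k\in\Z$ and $c\in\R$. Hence $0\to\R\to\Aff\to\cR\to0$ is exact. We put
$H=H^1(B,\cR)$.

A class in $H_\R$ is represented by a closed $\cR_\R$-valued one-form $\alpha$
on $B_0$ that vanishes near the nodes. The class is zero exactly when
$\alpha=d\beta$ for a section $\beta$ that is a constant multiple of $dq$ near
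each node. In an oriented integral basis, the pairing is
\[
\alpha\cdot\alpha'=\int_B(\alpha_1\wedge\alpha_2'-\alpha_2\wedge\alpha_1').
\]
We identify vectors with covectors by the area form. Near a node, the
tautological vector-valued one-form $\vartheta$ is the differential of the
position vector from the node. Subtracting the differentials of cut-offs of
these vectors gives the period $v$, and $v^2=2\,\mathrm{area}(B)$.

The almost toric four-manifold over $B$ is a K3 surface \cite{LS}. If $F$ is the
fiber class, then $H=F^\perp/\Z F\cong\mathrm{II}_{2,18}$ and $v$ is the
symplectic class \cite[\S\S3.1.1, 6.7.1]{KS}. The connecting map
$H\to H^2(B,\R)$ is the pairing with $v$, up to sign. Therefore
\begin{equation}\label{Hv}
H^1(B,\Aff)=H_v .
\end{equation}
If $B$ is rational, then $v\in H_\Q$ and $H_v$ has signature $(1,18)$.

Let $B'$ be obtained from $B$ by a slide along $I$. Torsors under $\cR$ or
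$\Aff$ are trivial near $I$, and the sections of these sheaves over a thin
neighborhood of $I$ are the same for $B$ and $B'$. So we may use \v Cech
cocycles for a cover of which only one member meets $I$, or forms that vanish
near $I$. These make sense on both spheres. This is the transport of $H$ along
the slide. It preserves the pairing and $v$.

\subsection{Reduction to rational spheres}

\begin{lem}\label{reduce}
It suffices to prove Theorem \ref{main} for rational affine spheres.
\end{lem}

\begin{proof}
Let $u$ be a small closed form as above, vanishing near the nodes. The local
primitives of $\vartheta+u$ define an affine sphere $B(u)$ on the same set, with
period $v+[u]$. Suppose that $u-u'=d\beta$, where $\beta$ is small and is a
constant invariant vector near each node. The map $b\mapsto b+\beta(b)$, formed
in $B(u')$, is an isomorphism from $B(u)$ to a sphere obtained from $B(u')$ by
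small slides. Indeed, it pulls $\vartheta+u'$ back to $\vartheta+u$, and near a
node it is the translation $(a,q)\mapsto(a+c,q)$ from $B_s$ to $B_{s+c}$.

Let $\ell$ have segments $I_1,\dots,I_k$, and put $g=\mon(\ell)$. Let
$V\subset H_\Q$ be the smallest subspace with $v\in V_\R$. Since $g$ fixes $v$,
it fixes $V$ pointwise. For $\epsilon\in V_\R$, represent the transport of
$\epsilon$ to $B^{j-1}$ by a form $u_j$ that vanishes near the nodes and near
$I_j$, chosen linearly in $\epsilon$. Put $u_{k+1}=\iota^*u_1$.

For small $\epsilon$, the sphere $B^{j-1}(u_j)$ slides along $I_j$ to
$B^j(u_j)$. On $B^j$ the forms $u_j$ and $u_{j+1}$ are cohomologous. For $j=k$
this is because $g\epsilon=\epsilon$. By the first paragraph, we pass from
$B^j(u_j)$ to $B^j(u_{j+1})$ by small slides and an isomorphism close to the
identity. We obtain a slide loop $\ell_\epsilon$ at $B(u_1)$ with
$\mon(\ell_\epsilon)=g$, and $\pl(\ell_\epsilon)\to\pl(\ell)$ uniformly as
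$\epsilon\to0$.

Now let $\epsilon\to0$ with $v+\epsilon\in V$. The holonomy of $B(u_1)$ then
lies in $SL_2(\Z)\ltimes\Q^2$ for a suitable origin. The invariant lines of the
nodes are rational, so small slides make $B(u_1)$ rational. Conjugation by these
slides does not affect the assertions of the theorem, which therefore hold for
$\ell_\epsilon$. The conditions $g\in O_v$ and $g\in O_{v+\epsilon}$ both say
that $g$ preserves the orientation of positive two-planes. An integral class
orthogonal to $v$ is orthogonal to $V$, so $W_v\subset W_{v+\epsilon}$. Thus
$g\in O_v$. If $g\in W_v$, then $g=1$ and
$\pl(\ell)=\lim\pl(\ell_\epsilon)=\mathrm{id}$.
\end{proof}

\subsection{Cells}\label{ss_cells}
A \emph{toric cell} is a point, a segment or a compact convex polygon in an
affine chart of $B_0$, with rational slopes. A \emph{nodal cell} is a subset
which, in coordinates (\ref{charts}), has the form
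\begin{equation}\label{N}
N=\{a\ge a_0,\ \ a-\mu(q)\le a_1,\ \ |q|\le r\},\qquad
a_0<s<a_1,\quad 0<r<a_1-a_0 .
\end{equation}
It is a quadrilateral whose left side is straight in $U^-$ and whose right side
is straight in $U^+$. A toric cell in $N$ lies in $U^-$ or in $U^+$, because its
intersection with $\{q=0\}$ is connected.

A \emph{decomposition} of $B$ is a finite regular cell decomposition into toric
cells and $24$ disjoint nodal cells. A side of a two-cell may consist of several
edges. Arbitrarily fine decompositions exist: remove small nodal cells, draw the
boundaries of small parallelograms covering the rest, and cut the resulting
regions into convex pieces by prolonging their sides. We write $\sigma$, $e$,
$p$ for two-cells, edges and vertices.

\section{The median fibration near a node: B side}\label{s_B}

\subsection{$K$-affine structures}
Write $|\cdot|=\exp(-\val)$. Following \cite[\S7]{KS}, a \emph{$K$-affine
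structure} is an extension $1\to K^\times\to\cA\to\cR\to0$ of sheaves on $B_0$,
with a homomorphism $\val:\cA\to\Aff$ that extends the valuation and lifts the
projection to $\cR$. Near each node we require it to be isomorphic to the
following structure $\cA_s$ on $B_s$. It has generators $[x],[z]$ on $U^-$ and
$[y],[z]$ on $U^+$, with
\[
[x][y]=1\ \ (q>0),\qquad [x][y]=[z]\ \ (q<0),\qquad
\val[x]=a,\quad \val[z]=q .
\]
A slide transports $\cA$ by replacing $\cA_s$ with $\cA_{s'}$ near $I$.

For a toric cell $\tau$, choose oriented generators $\xi_1,\xi_2$ of
$\cA(\tau)$. Let $M_\tau$ be the affinoid domain
$\{(\val\xi_1,\val\xi_2)\in\tau\}$ in the torus with these coordinates, and let
$A_\tau$ be its algebra. The \emph{monomials} of $\tau$ are the elements of
$\cA(\tau)$. The form $\Omega=d\log\xi_1\wedge d\log\xi_2$, its Poisson bracket,
and the constant term $\ct:A_\tau\to K$ do not depend on the generators. A unit
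of $A_\tau$ has a dominant monomial. So it can be written uniquely as
$\xi\exp(g)$, with $\xi$ a monomial, $\|g\|<1$ and $\ct g=0$. Here and below
$\|\cdot\|$ is the supremum norm.

\subsection{The local model}
Equip $S$ with
$\Omega=d\log x\wedge d\log z=-d\log y\wedge d\log z$. For $b=(a,q)$, let
$\gamma(b)\in S$ be the Gauss point with $\val x=a$ and $\val z=q$ in the torus
$\{x\neq0\}$.

\begin{lem}\label{model}
The map $\pi_s$ is continuous and has the following properties.
\begin{enumerate}
\item[(a)] Over $U^-$ it is the tropicalization map of the torus with
coordinates $(x,z)$. Over $U^+$ it is that of the torus with coordinates
$(y^{-1},z)$.
\item[(b)] For $N$ as in (\ref{N}), the preimage $\pi_s^{-1}(N)$ is the affinoid
domain
\[
M_N=\{\val x\ge a_0,\ \ \val y\ge-a_1,\ \ |\val z|\le r\}.
\]
\item[(c)] We have $\pi_s\circ\gamma=\mathrm{id}$. If $I$ joins $(s,0)$ to
$(s',0)$, then $\pi_s^{-1}(I)=\pi_{s'}^{-1}(I)$, and $\pi_s=\pi_{s'}$ outside
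this set.
\end{enumerate}
\end{lem}

\begin{proof}
Put $q=\val z$. The equation of $S$ gives $\mu(q)-\val y\le\val x$, with
equality if $q\ne0$. So the first component of $\pi_s$ is the point of the
interval $[\mu(q)-\val y,\ \val x]$ that is nearest to $s$. It is finite and
continuous. If $q=0$, it equals $\val x$ when $\val x<s$, it equals $-\val y$
when $-\val y>s$, and it equals $s$ otherwise. This gives (a) and (b). At
$\gamma(a,q)$ the interval is the single point $a$. Finally, if the points of an
interval nearest to $s$ and to $s'$ differ, then both lie between $s$ and $s'$.
This gives (c).
\end{proof}

The \emph{monomials} of $N$ are $cx^nz^k$ and $cy^nz^k$, with $c\in K^\times$,
$n\ge0$ and $k\in\Z$. Their valuations at $\gamma(a,q)$ are $\val c+na+kq$ and
$\val c+n(\mu(q)-a)+kq$. Let $A_N$ be the algebra of $M_N$. Since
$r<a_1-a_0$, replacing $xy$ by $1+z$ does not increase the norm of a term. Thus,
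for a cell $P$ of either kind, every $f\in A_P$ is uniquely a convergent sum of
non-proportional monomials $\xi$. For $b\in P$ we have
\begin{equation}\label{gauss}
|f|_b:=|f(\gamma(b))|=\max_\xi|\xi|_b,\qquad
|\{f,g\}|_b\le|f|_b\,|g|_b .
\end{equation}
For nodal cells this is seen by expanding in powers of $x$ and using that
$x\partial_x$ and $z\partial_z$ do not increase the Gauss norm. On the fiber
over $b$ we have $|x|\le|x|_b$, $|y|\le|y|_b$ and $|z|=|z|_b$. Hence $|f|_b$ is
the maximum of $|f|$ on that fiber, and $\|f\|=\max_{b\in P}|f|_b$.

The model does not depend on the identification of $\cA$ with $\cA_s$. Two
identifications commute with the monodromy, so they differ by a composition of
the changes induced by
\[
(x,y,z)\mapsto(cxz^k,\ c^{-1}yz^{-k},\ z),\qquad
(x,y,z)\mapsto(y,\ xz^{-1},\ z^{-1}).
\]
These automorphisms preserve $\Omega$ and are monomial in the charts of Lemma
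\ref{model}(a). By (\ref{median}), they carry the fibers of $\pi_s$ to those of
$\pi_{s+\val c}$ and of $\pi_{-s}$ respectively.

\subsection{Hamiltonian automorphisms}
For $h\in A_P$ with $\|h\|<1$, the series $E(h)=\exp\{h,\cdot\}$ converges,
since nonzero integers have absolute value one. It is an automorphism of
$(M_P,\Omega)$, and it determines $h$ up to a constant. By (\ref{gauss}) and the
Campbell--Hausdorff formula,
\begin{equation}\label{BCH}
|E(h)f-f|_b\le\|h\|\,|f|_b,\qquad
E(h)E(h')=E(h+h'+h''),\quad \|h''\|\le\|h\|\,\|h'\|.
\end{equation}
So these automorphisms form a group $\Ham(P)$. They fix $\gamma$ by the first
inequality. They also preserve each fiber. Indeed, a smooth fiber is defined by
prescribing the absolute values of two coordinates, and the singular fiber is
$\{\val x\ge s,\ \val y\ge-s,\ \val z=0\}$.

\begin{lem}\label{ham}
Let $\tau$ be a toric cell. An automorphism $\phi$ of $(M_\tau,\Omega)$ lies in
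$\Ham(\tau)$ if and only if $\phi^*\xi_i=\xi_i\exp(g_i)$ with $\|g_i\|<1$ and
$\ct g_i=0$ for $i=1,2$. Such automorphisms preserve $\ct$.
\end{lem}

\begin{proof}
Suppose $\phi^*\xi_i=\xi_i\exp(g_i)$ with $\|g_i\|<1$, as holds for all elements
of $\Ham(\tau)$. Then $\|\phi^*-1\|<1$, and $D=\log\phi^*$ is a derivation of
norm less than one. The logarithm of the action of $\phi$ on two-forms is the
Lie derivative along $D$, so $D$ preserves $\Omega$. With $a_i=D\xi_i/\xi_i$,
this says $\sum\xi_i\partial_ia_i=0$. Hence $Df=\sum\xi_i\partial_i(a_if)$ has
no constant term, for every $f$. It follows that $\phi$ preserves $\ct$, and the
identity $g_i=\sum_{j\ge1}D^{j-1}a_i/j!$ gives $\ct g_i=\ct a_i$. Comparing
Laurent coefficients, we see that $D=\{h,\cdot\}$ for some $h$ exactly when
$\ct a_1=\ct a_2=0$. In that case we may take $\|h\|=\max\|a_i\|$.
\end{proof}

In particular, membership in $\Ham(\tau)$ can be checked on a finite cover of
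$\tau$ by cells. Over a toric cell $\tau\subset\{q\neq0\}$, the two charts of
Lemma \ref{model}(a) differ by the factor $1+z$ or $1+z^{-1}$, hence by an
element of $\Ham(\tau)$. We may use either chart to regard $M_\tau$ as a domain
in $M_N$.

\begin{defn}\label{real}
A \emph{realization} of $(B,\cA)$ is a Hausdorff $K$-analytic space $X$ with a
continuous map $\pi:X\to B$ and charts $M_P\cong\pi^{-1}(P)$ over $P$, for a
family of cells $P$ whose interiors cover $B$. Any two charts must differ by an
element of $\Ham(\tau)$ over every toric cell $\tau$ in their overlap. A chart
compatible with these is \emph{admissible}. An isomorphism of realizations is an
isomorphism over $B$ that preserves admissible charts.
\end{defn}

A realization is smooth and proper, since it is compact, separated and without
boundary. The forms $\Omega$ and the sections $\gamma$ of the charts glue.

\begin{rmk}\label{KSrmk}
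Let $(X,\Omega,\pi)$ be locally isomorphic to our models. The $K$-affine
structure that \cite[\S7.2]{KS} assigns to it is the sheaf of units modulo the
elements $\exp(g)$ with $\|g\|<1$ and $\ct g=0$. By Lemma \ref{ham}, the triple
is a realization of this structure. The surfaces of \cite[Theorem 5]{KS} are of
this form. They are glued from tori by symplectomorphisms and from the model of
\cite[\S8]{KS}, which is $(S,\pi_0)$ up to a homeomorphism of the base. Their
$K$-affine structure is the prescribed one for every choice of lines. So Theorem
\ref{unique} applies to them.
\end{rmk}

\subsection{Sliding a realization}
Suppose that a segment $e$ cuts a two-dimensional cell $P$ into cells $P_1$ and
$P_2$. We assume either that $P$ is toric, or that $P$ and $P_1$ are nodal and
$e$ is parallel to the left or right side that it cuts off.

\begin{lem}\label{cartan}
\leavevmode
\begin{enumerate}
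\item[(a)] Charts over $P_1$ and $P_2$ that differ by an element of $\Ham(e)$
can be modified by elements of $\Ham(P_1)$ and $\Ham(P_2)$ so that they glue to
a chart over $P$.
\item[(b)] A line bundle on $M_P$ that is trivial over $P_1$ and over $P_2$ is
trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Every monomial of $e$ extends to $P_1$ or to $P_2$ with the same norm. If $P$ is
toric and the valuation attains its minimum over $P$ in one piece, take the
other piece and use convexity. If $P$ is nodal and $e$ is on the left, extend
$x^nz^k$ to $P_1$ for $n\ge0$ and to $P_2$ for $n<0$. On the right, use $y$.
Hence every $h\in A_e$ is a sum $h_1+h_2$ with $h_i\in A_{P_i}$ and
$\|h_i\|\le\|h\|$.

By (\ref{BCH}), $E(h)=E(h_1)E(h')E(h_2)$ with $\|h'\|\le\|h\|^2$. Iterating
gives (a). In (b), the transition function is $\xi\exp(h)$. The monomial $\xi$
extends to a unit over the toric cell $P_2$, and
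$\exp(h)=\exp(h_1)\exp(h_2)$.
\end{proof}

\begin{prop}\label{slide}
Let $(X,\pi)$ realize $(B,\cA)$, and let $(B',\cA')$ be obtained by a slide
along $I$. Then $(B',\cA')$ has a realization $(X,\pi')$ with the same space
$X$, the same $\Omega$ and the same $\gamma$. We have
$\pi'^{-1}(I)=\pi^{-1}(I)$, and $\pi'=\pi$ outside this set. A line bundle on
$X$ that is locally trivial over $B$ is trivial over a neighborhood of $I$.
\end{prop}

\begin{proof}
Take a nodal cell $N$ containing $I$ in its interior. If its height $r$ is small
enough, it is cut into a small nodal cell and a chain of rectangles, each of
which has an admissible chart. By Lemma \ref{cartan}(a), $N$ has an admissible
chart. In this chart, replace $\pi_s$ by $\pi_{s'}$. By Lemma \ref{model}, the
result is a realization with the stated properties. The last assertion follows
in the same way from Lemma \ref{cartan}(b).
\end{proof}

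\section{Global gluing construction}\label{s_glue}

\subsection{The leading complex}
Fix a decomposition and orient its cells. Put
\[
C^0=\bigoplus_\sigma A_\sigma,\qquad C^1=\bigoplus_eA_e,\qquad
C^2=\bigoplus_pA_p,
\]
with the maximum norm. Let $\bar C$ be the quotient by the constants in each
summand.

For a monomial $\xi$ of a cell $\tau$, let $F(\tau,\xi)\subset\tau$ be the set
where $\val\xi$ is minimal. Let $\tau'$ be a face of $\tau$ of codimension one.
The \emph{leading restriction} of $\xi$ to $\tau'$ is the corresponding monomial
of $\tau'$ if $\tau'$ meets $F(\tau,\xi)$, and is zero otherwise.

For a nodal cell this has the following meaning. If $n>0$, the set
$F(N,x^nz^k)$ is the left side or one of its corners. The edges meeting it lie
in $U^-$, where $x^nz^k$ is a monomial. The same holds for $y^nz^k$ on the
right, and $F(N,z^k)$ is the top or the bottom side for $k\ne0$. Thus, just as
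for a toric quadrilateral, the monomials with a given corner or side as minimum
set correspond, up to scalars, to the integral covectors with that minimum set.

There is a constant $\lambda<1$ such that each restriction map differs from the
leading one by an operator of norm at most $\lambda$. For a toric cell, a
nonzero value of $\min_{\tau'}\val\xi-\min_\tau\val\xi$ is at least the shortest
lattice length of an edge. Indeed, it is a sum of nonnegative integer multiples
of such lengths along a monotone boundary path. The same argument applies to
$x^nz^k$ on the left, top and bottom sides of $N$, and to $z^k$ on all sides. On
the right side, the valuation of $x^nz^k$ with $n>0$ exceeds its minimum by at
least $a_1-a_0-r$. The case of $y^nz^k$ is symmetric. Changing charts by
finitely many Hamiltonian automorphisms only increases $\lambda$ within $(0,1)$,
by (\ref{BCH}).

Let $d_0:C^j\to C^{j+1}$ be the sum of the leading restrictions with the
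incidence signs. Then $d_0^2=0$.

\begin{lem}\label{acyclic}
There is an operator $\eta$ on $\bar C$ of degree $-1$ with
$d_0\eta+\eta d_0=1$ and $\|\eta\|\le1$.
\end{lem}

\begin{proof}
The space $\bar C$ is the completed orthogonal sum of the lines spanned by the
nonconstant monomials. We index these lines by pairs $(\tau,m)$ of a cell and a
nonzero integral covector, and we group them into blocks of two kinds.

(1) Let $p$ be a vertex, and let $m$ be positive on some edge leaving $p$. The
block consists of the pairs $(\tau,m)$ whose minimum set is $\{p\}$. The cells
that occur are $p$, the $j\ge1$ edges in the open half-plane $m>0$, and the
$j-1$ two-cells between consecutive ones. The block is the augmented chain
complex $K^{j-1}\to K^j\to K$ of a path, which is exact.

(2) Let $F$ be a side of a two-cell $\sigma$, made of $j$ edges, and let $m$
vanish along $F$ and be positive into $\sigma$. The block consists of the pairs
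$(\tau,m)$ where $\tau$ is $\sigma$, an edge of $F$, or an interior vertex of
$F$. The induced complex $K\to K^j\to K^{j-1}$ is exact.

Every pair lies in exactly one block. For edges and two-cells this is read from
the minimum set. If $(p,m)$ is not covered by (1), then the half-plane $m>0$
contains no edge. By convexity its closure is the tangent cone of a two-cell, so
$(p,m)$ is covered by (2).

Write $d_0=d'+d''$, where $d'$ preserves the blocks. The operator $d''$ vanishes
on blocks of the first kind and maps those of the second kind into the first.
The monomials in a block can be normalized to define one section of $\cA$. They
then have equal norms, and $d'$ has a contraction $\eta'$ with entries $0,\pm1$.
Now $d_0\eta'+\eta'd_0=1+Z$, where $Z=d''\eta'+\eta'd''$ commutes with $d_0$ and
$Z^2=0$. Take $\eta=\eta'(1-Z)$.
\end{proof}

Suppose that a realization $X$ has admissible charts over all cells. They
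identify $A_\tau$ with the functions on $\pi^{-1}(\tau)$. The restriction maps
of $X$ define a differential $d$ on $C$ with $\|d-d_0\|<1$.

\begin{cor}\label{contract}
The complex $(\bar C,d)$ has a contraction of norm at most one.
\end{cor}

\begin{proof}
The operator $d\eta+\eta d$ commutes with $d$ and is at distance less than one
from the identity. Compose $\eta$ with its inverse.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}
\emph{Existence.} Fix a decomposition. For each edge $e$, identify the two
copies of $M_e$ in the adjacent spaces $M_\sigma$ by an element of $\Ham(e)$,
initially the identity. Going around a vertex $p$ gives an automorphism
$E(h_p)$ of $M_p$. At first it comes only from the two charts of a nodal cell.
Enlarging $\lambda<1$, we may assume that all the Hamiltonians involved have
norm at most $\lambda$.

Regard $h=(h_p)$ as an element of $\bar C^2$. Compose the gluing map of each
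edge $e$ with $E(k_e)$, where $k=-\eta h$. By (\ref{BCH}), the new value of $h$
differs from $h+d_0k=0$ by an element of norm at most $\lambda\|h\|$. Iteration
converges to gluing maps with $h=0$. The $M_\sigma$ then glue to a Hausdorff
analytic space $X$ over $B$ \cite[Proposition 1.3.3]{Ber}.

It remains to find a chart around a point $b$ of the one-skeleton. The lines
spanned by the edges through $b$ cut a small toric cell around $b$ into convex
pieces. Each piece lies in a two-cell and so has a chart. We glue these charts
by Lemma \ref{cartan}(a), by induction on the number of lines. All the charts
obtained are compatible, by Lemma \ref{ham}.

\emph{Uniqueness.} Let $X$ and $X'$ be realizations. Choose a decomposition so
fine that both have admissible charts over all cells. These give isomorphisms
$\phi_\sigma:\pi^{-1}(\sigma)\to\pi'^{-1}(\sigma)$. Over an edge $e$, the two
adjacent isomorphisms differ by an automorphism $E(h_e)$ of $\pi^{-1}(e)$.
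Regard $h=(h_e)$ as an element of the complex $(\bar C,d)$ of $X$, so that
$\|h\|<1$.

The product of the $E(\pm h_e)$ around a vertex is the identity. Hence
$\|dh\|\le\|h\|^2$ by (\ref{BCH}). Corollary \ref{contract} gives
$k\in\bar C^0$ with $\|k\|\le\|h\|$ and $\|h-dk\|\le\|h\|^2$. Composing
$\phi_\sigma$ with $E(-k_\sigma)$ replaces $h$ by an element of norm at most
$\|h\|^2$. Iteration converges to isomorphisms that agree over all edges. They
glue to an isomorphism of realizations. \qed

\section{Proof of main theorem}\label{s_proof}

From now on $K=\Lambda$. It is algebraically closed, with value group $\R$ and
residue field $\C$. The canonical $\Lambda$-affine structure is
\[
\cA_B=(\Lambda^\times\times\Aff)\big/\{(T^c,-c)\mid c\in\R\}.
\]
We write $T^f$ for the class of $f\in\Aff$, so that $\val T^f=f$. Near a node,
take $[x]=T^a$ and $[z]=T^q$. This structure is preserved by oriented affine
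isomorphisms and by slides. Let $X=X(B)$ be its realization.

\subsection{Line bundles}
Let $\Pic_\pi=H^1(B,\pi_*\cO_X^\times)\subset\Pic X$ be the group of line
bundles that are locally trivial over $B$. For a unit $u$, the function
$b\mapsto\val u(\gamma(b))$ is a section of $\Aff$. By (\ref{Hv}), we obtain a
homomorphism
\[
c:\Pic_\pi\to H_v .
\]

\begin{prop}\label{pic}
The map $c$ is an isomorphism. A slide, performed as in Proposition \ref{slide},
preserves $\Pic_\pi$ and commutes with $c$.
\end{prop}

\begin{proof}
Use a fine decomposition. A class in $H^1(B,\Aff)$ is given by functions
$f_e\in\Aff(e)$ whose signed sum around each vertex is zero. The admissible
charts turn the $T^{f_e}$ into units on $\pi^{-1}(e)$. By Lemma \ref{ham}, their
product around $p$ is $\exp(g_p)$ with $\|g_p\|<1$ and $\ct g_p=0$. By Corollary
\ref{contract}, there are $g_e$ with $\|g_e\|<1$ and $d(g_e)=-(g_p)$ modulo
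constants. If we take $\ct g_e=0$, then this equality holds exactly, because
restriction between toric cells preserves $\ct$. The units
\begin{equation}\label{cocycle}
T^{f_e}\exp(g_e)
\end{equation}
form a cocycle and define a line bundle. It lies in $\Pic_\pi$ by Lemma
\ref{cartan}(b), applied as in the existence proof above. Its class is read from
the dominant monomials, so it is the given one.

Suppose $c(L)=0$. Choose frames of $L$ over the two-cells and multiply them by
suitable units $T^{f_\sigma}$. The transition functions become $c_e\exp(g_e)$
with $c_e\in\Lambda^\times$ and $\|g_e\|<1$. The $g_e$ form a cocycle in
$\bar C^1$. By Corollary \ref{contract}, multiplying the frames by suitable
units $\exp(g_\sigma)$ makes the transition functions constant. Since
$H^1(S^2,\Lambda^\times)=0$, the bundle is trivial.

For a slide along $I$, Proposition \ref{slide} allows us to present $L$ on a
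cover of which only one member meets $I$. The same cocycle then computes $c(L)$
for both fibrations.
\end{proof}

\subsection{Projectivity}
We use two results on a smooth proper connected rigid surface over $\Lambda$.
Serre duality holds \cite{vdP}. If the surface has two algebraically independent
meromorphic functions, then it is projective (\cite[\S5]{Ueno},
\cite[\S4.1]{Mit}).

\begin{prop}\label{proj}
If $B$ is rational, then $X$ is a projective K3 surface and $c$ is an isometry.
\end{prop}

\begin{proof}
Start with a fine decomposition with rational vertices. Split each nodal cell
into a smaller one and four trapezoids, and cone each toric two-cell from a
rational interior point. Now the toric two-cells are triangles, each side of a
nodal cell is one edge, and two cells that meet do so in a common face.

The domains $\pi^{-1}(\sigma)$ form an affinoid cover whose nonempty
intersections are domains $\pi^{-1}(\tau)$. By Tate's acyclicity theorem, the
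cohomology of a line bundle $L$ is the derived limit of its sections over the
poset of cells. It is therefore computed by the cochain complex of the dual
decomposition, which is the complex $C(L)$ defined like $(C,d)$. In particular,
Corollary \ref{contract} gives $H^*(X,\cO_X)=H^*(S^2,\Lambda)$.

\emph{Step 1: the square of a class.} Let $w\in H_v$. Since $B$ is rational, $w$
is represented by functions $f_e$ with rational constant terms. At each vertex
$p$, choose rational numbers $f_\sigma(p)$, for $\sigma\ni p$, whose differences
across the edges are the $f_e(p)$. We may take $f_\sigma(p)=0$ for nodal
$\sigma$, since the nodal cells are disjoint. Extend linearly over the triangles
and by zero over the nodal cells. After replacing $w$ by a positive multiple,
the $f_\sigma$ have integral slopes. Subtracting their coboundary, we may assume
that each $f_e$ vanishes along $e$.

The cells at $p$ form a complete fan, which defines a complex toric surface
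$Y_p$. The covectors $df_e$ are the jumps in slope of a function $\psi_p$ that
is integral linear on each cone. Let $D_p$ be the corresponding Cartier divisor.
Then $D_p^2$ is twice the signed area enclosed by the successive slopes of
$\psi_p$. Indeed, both quantities are quadratic in $\psi_p$, and they agree for
ample divisors \cite[\S5.3]{Ful}.

Represent $w$, up to sign, by the form $\alpha$ obtained by smoothing the jumps
in slope and differentiating. It vanishes near the nodes. Along an edge, away
from the vertices, it takes values in a line, so $\alpha_1\wedge\alpha_2=0$
there. Near $p$, Stokes' formula shows that $\int\alpha_1\wedge\alpha_2$ is the
signed area above. Hence
\begin{equation}\label{square}
w^2=\sum_pD_p^2 .
\end{equation}

\emph{Step 2: the Euler characteristic.} Let $L$ be defined by (\ref{cocycle}).
Its transition functions have absolute value one over the edges. Thus $C(L^k)$
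has an orthonormal basis consisting of the frames multiplied by normalized
monomials. As in \S\ref{s_glue}, its differential is $\tilde d+d_1$, where
$\tilde d$ has entries $0,\pm1$ and $\|d_1\|<1$. Let $\tilde C_k$ be the complex
over $\C$ with this basis and differential $\tilde d$.

Filter $\tilde C_k$ by the dimension of the minimum set of a monomial. The
associated graded complex is a sum over the cells.
\begin{itemize}
\item A two-cell contributes one generator.
\item An edge contributes the \v Cech complex of a line bundle of degree $O(k)$
on $\mathbb P^1$.
\item A vertex $p$ contributes the pairs $(\tau,m)$ for which $m+k\psi_p$ is
positive on the rays of the cone of $\tau$. These form the complex of sections
of $\cO(kD_p+K_{Y_p})$ over the invariant affine charts of $Y_p$, which computes
the cohomology of this sheaf.
\end{itemize}
So $\tilde C_k$ has finite-dimensional cohomology. By Serre duality and
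Riemann--Roch on $Y_p$, together with (\ref{square}), its Euler characteristic
is $k^2w^2/2+O(k)$.

A $\C$-linear retraction of $\tilde C_k$ onto its cohomology extends to the
completion over $\Lambda$, with all maps of norm at most one. Since
$\|d_1\|<1$, the series of the homological perturbation lemma converge. Thus
$C(L^k)$ is homotopy equivalent to a finite-dimensional complex with the graded
dimension of $H^*(\tilde C_k)$. We conclude that
\begin{equation}\label{RR}
\chi(X,L^k)=\tfrac12k^2w^2+O(k).
\end{equation}

\emph{Step 3: meromorphic functions.} Choose $w$ with $w^2>0$. By Serre duality,
$h^0(L^k)+h^0(L^{-k})\ge\chi(X,L^k)$. After replacing $w$ by $-w$ if necessary,
there is $\kappa>0$ with $h^0(L^k)\ge\kappa k^2$ for infinitely many $k$.

By Gaussian elimination, $H^0(X,L^k)\subset C^0(L^k)$ has an orthonormal basis.
Its reduction is a space of $\tilde d$-cocycles of the same dimension. Such a
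cocycle is determined by its leading restrictions to the vertices, and its
restriction to $p$ is a section of $\cO(kD_p)$. So for some $p$ we obtain a
space of Laurent polynomials whose dimension is at least a fixed multiple of
$k^2$ and whose exponents have size $O(k)$.

For large $k$, the lexicographic leading exponents of this space cannot lie on
one line. Choose sections $s_0,s_1,s_2$ whose reductions at $p$ have affinely
independent leading exponents. The residues of $s_1/s_0$ and $s_2/s_0$ at
$\gamma(p)$ are algebraically independent over $\C$. Hence these meromorphic
functions are algebraically independent over $\Lambda$, and $X$ is projective.

The canonical bundle is trivial and $H^1(X,\cO_X)=0$, so $X$ is a K3 surface. By
(\ref{RR}), we have $L^2=c(L)^2$ for a positive multiple of any element of
$\Pic_\pi$. Thus $c$ is an isometry.
\end{proof}

\subsection{Proof of Theorem \ref{auto}}
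In view of Propositions \ref{pic} and \ref{proj}, it remains to construct
$\phi$. Applying Proposition \ref{slide} to the successive slides of $\ell$, we
obtain a realization $(X,\pi^k)$ of $(B^k,\cA_{B^k})$ with the same $\Omega$ and
$\gamma$. Then $(X,\iota\circ\pi^k)$ is a second realization of $(B,\cA_B)$,
whose section is $\gamma\circ\iota^{-1}$. Theorem \ref{unique} gives an
automorphism $\phi$ of $(X,\Omega)$ with
\[
\pi\circ\phi=\iota\circ\pi^k,\qquad \phi\circ\gamma\circ\iota^{-1}=\gamma .
\]
The second equation says that $\phi\circ\gamma=\gamma\circ\pl(\ell)$. The first
equation and Proposition \ref{pic} show that $\phi_*$ preserves $\Pic_\pi$ and
that $c\circ\phi_*=\mon(\ell)\circ c$. \qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{reduce}, we may assume that $B$ is rational. Let $\phi$ be given
by Theorem \ref{auto}. By GAGA it is a symplectic automorphism of the projective
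K3 surface $X$. As an abstract field $\Lambda$ is isomorphic to $\C$, so the
theory of complex K3 surfaces applies.

Project the ample cone of $X$ orthogonally to $H_v\otimes\R$. The orthogonal
complement of $H_v$ in $\Pic X$ is negative definite, so the image lies in one
component of the positive cone. If $\delta\in H_v$ and $\delta^2=-2$, then
$\delta$ or $-\delta$ is effective, so the image does not meet $\delta^\perp$.
Being convex, it lies in a single chamber. Since $\phi$ preserves the ample
cone, $\mon(\ell)$ preserves this chamber. Therefore $\mon(\ell)\in O_v$, and
$\mon(\ell)\in W_v$ implies $\mon(\ell)=1$.

Suppose that $\mon(\ell)=1$. Then $\phi$ acts trivially on $H_v$, which has rank
$19$. It also acts trivially on the transcendental lattice, because it is
symplectic. The Picard number is at most $20$, so the sum of these two lattices
is nondegenerate of corank at most one in $H^2(X,\Z)$. Hence $\phi^*$ is the
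identity or an involution whose anti-invariant part has rank one.

An automorphism of a K3 surface is determined by its action on $H^2$, and a
symplectic involution has an anti-invariant lattice of rank eight
\cite[Chapter 15]{Huy}. So $\phi=\mathrm{id}$. From
$\phi\circ\gamma=\gamma\circ\pl(\ell)$ we get $\pl(\ell)=\mathrm{id}$.

Finally, both monodromies are multiplicative under concatenation of loops. Thus
$\pl$ descends to the image of $\mon$ in $O_v/W_v\cong\Gamma_v$. For the loops
in $\mathcal F_v$ this image is $\Gamma_v$, which proves Conjecture \ref{conj}.
\qed

\end{document}
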